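\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\def\R{\mathbb R}
\def\G{\Gamma}
\def\cG{\mathcal G}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cN{\mathcal N}
\def\cV{\mathcal V}
\def\cP{\mathcal P}

\begin{document}

\centerline{\Large Entropy rigidity of nonuniform lattices}
\centerline{\Large in pinched negatively curved manifolds}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Three exponential rates are attached to a negatively curved manifold of finite volume: the growth of volume in its universal cover, the growth of the orbits of its fundamental group, and the entropy of its Liouville measure. We show that, if the manifold has a cusp, the third can equal one of the first two only when the manifold is locally symmetric.

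In all that follows, $X$ is a smooth Hadamard manifold of dimension $N\geq 3$ with $-b^2\leq K_X\leq -a^2<0$. The ratio $b/a$ is arbitrary. We also assume:

\medskip
\centerline{(B)\quad {\it each covariant derivative of the curvature tensor is bounded on $X$.}}
\medskip

\noindent A {\it lattice} is a torsion free discrete group $\G\subset Is(X)$ such that $M=X/\G$ has finite volume. It is {\it nonuniform} if $M$ is not compact. Fix $o\in X$. The volume entropy of $X$ and the critical exponent of $\G$ are
$$\omega(X)=\limsup_{R\to\infty}\frac{\ln vol\,B(o,R)}{R},\qquad
\delta(\G)=\limsup_{R\to\infty}\frac{\ln\sharp\{\gamma\in\G: d(o,\gamma o)\leq R\}}{R}.$$
Let $h(M)$ be the entropy of the geodesic flow $\phi_t$ on the unit tangent bundle $SM$ with respect to the normalized Liouville measure. One always has
\begin{equation}\label{chain}
h(M)\leq\delta(\G)\leq\omega(X).
\end{equation}

The second inequality was studied by Dal'bo, Peign\'e, Picaud and Sambusetti \cite{DPPS}. They showed that it may be strict. They also showed that it is an equality when $\G$ is {\it parabolically $1/2$-pinched}, that is, when the upper growth exponent $\delta(\cP)$ of each maximal parabolic subgroup $\cP$ is at most twice its lower growth exponent $\delta^-(\cP)$.

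The first inequality is the variational principle of Otal and Peign\'e \cite{OP}. For compact $M$, its equality case is the subject of Katok's entropy conjecture: equality should force $X$ to be symmetric. Katok \cite{Ka} proved this for surfaces, and Flaminio \cite{Fl} and Humbert \cite{Hu} obtained infinitesimal and local versions in higher dimension. The conjecture for closed manifolds is settled in the recent preprint \cite{OAI}. As far as we know, the case of nonuniform lattices has remained open. It cannot be taken for granted, since cusps destroy several features of the compact theory, such as the equality $\delta(\G)=\omega(X)$ and the existence of a measure of maximal entropy \cite{DOP}. We shall prove

\begin{theo}\label{main}
Let $\G$ be a nonuniform lattice of $X$. Then $h(M)=\delta(\G)$ if and only if $X$ is a symmetric space. The same holds with $\omega(X)$ in place of $\delta(\G)$.
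\end{theo}

Together with \cite{OAI}, this gives Katok's conjecture for all lattices of $X$. The proof splits into two statements. For $v\in SX$, let $H(v)$ be the mean curvature (the trace of the second fundamental form), at the base point of $v$, of the horosphere centered at $v(+\infty)$. Let $E^s$ and $E^u$ be the stable and unstable bundles of the geodesic flow.

\begin{theo}\label{smooth}
Let $\G$ be a nonuniform lattice of $X$. Assume that $H$ has the same mean value on all closed geodesics of $M$. Then $E^s$ and $E^u$ are of class $C^\infty$.
\end{theo}

\begin{theo}\label{bfl}
Let $\G$ be a nonuniform lattice of $X$. If $E^s$ and $E^u$ are of class $C^\infty$, then $X$ is a symmetric space.
\end{theo}

For uniform lattices, Theorem \ref{bfl} is due to Benoist, Foulon and Labourie \cite{BFL} and Besson, Courtois and Gallot \cite{BCG}. With the work of Foulon and Labourie \cite{FL}, it gave the Lichnerowicz conjecture for closed manifolds of negative curvature. The two theorems above give the finite volume version.

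\begin{coro}\label{lich}
If $X$ admits a nonuniform lattice and all its horospheres have the same constant mean curvature, then $X$ is symmetric. In particular, a harmonic Hadamard manifold of pinched negative curvature which admits a nonuniform lattice is symmetric.
\end{coro}

In the second assertion (B) is automatic, by elliptic regularity for Einstein metrics. Elsewhere our proofs do need (B), which is not assumed in \cite{DPPS}.

The cusp plays an active part in Theorem \ref{smooth}. The hypothesis yields a bilinear identity between two objects, one smooth along stable leaves and the other along unstable leaves. If $E^s$ is not smooth, this identity produces an isotropic invariant subbundle, defined only on a dense family of leaves. Deep in a cusp, the collapse of the horospheres lets us assemble two pieces of such leaves into a whole sphere of directions. A degree argument on this sphere gives a contradiction.

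We do not use \cite{OAI}. Sections 2 and 3 do not involve cusps, and we claim no priority for them over that preprint. Several ideas come from earlier work. Constraining $E^s$ by smooth algebraic equations goes back to \cite{FL}, and Lemma \ref{orbit} is a variant of Zimmer's cocycle reduction \cite{Zi}. The study of $E^s$ modulo smooth functions along unstable leaves is related to the templates of Tsujii and Zhang \cite{TZ}. Topological obstructions on the fibres of $SM$ appear in Brin and Gromov \cite{BG}, and the frames of Lemma \ref{frame} are a simple case of the theory of collapse \cite{CFG}. Section 5 starts from Gromov's open-dense theorem, as does \cite{BFL}, and ends in the spirit of Peign\'e and Sambusetti \cite{PS}.

Section 2 introduces regular subbundles over the space of geodesics. In Section 3 we prove that either $E^s$ is smooth or an isotropic regular subbundle exists. Section 4 excludes the second case. Theorems \ref{bfl} and \ref{main} are proved in Section 5; there we need the equality $\delta(\G)=\omega(X)$ of \cite{DPPS}. Two analytic lemmas are left to the Appendix.

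\medskip
\noindent{\bf Notations.} We put $n=N-1\geq2$ and write $\partial X$ for the boundary at infinity. The Busemann function of $\xi\in\partial X$ vanishing at $o$ is $B_\xi$. Smooth means $C^\infty$, and $C$ denotes a constant which may change from line to line. In proving Theorems \ref{smooth} and \ref{bfl} we may pass to a subgroup of index two, so we assume $M$ oriented.

\section{The space of geodesics and regular subbundles}

Let $\cG=SX/\R$ be the smooth manifold of oriented geodesics of $X$. We write $(\eta,\xi)$ for the geodesic from $\eta$ to $\xi$. The tangent space $T_z\cG$ is the space of normal Jacobi fields along $z$. A unit vector $v$ tangent to $z$ identifies it with the pairs $(J,J')\in v^\perp\oplus v^\perp$, and hence gives it a norm. The symplectic form $\varpi=\langle J_1,J_2'\rangle-\langle J_1',J_2\rangle$ is $\G$-invariant. The {\it flip} $\iota(\eta,\xi)=(\xi,\eta)$ changes $\varpi$ to $-\varpi$, and maps $(J,J')$ at $v$ to $(J,-J')$ at $-v$. We have $T\cG=E^s\oplus E^u$, where
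\begin{equation}\label{riccati}
E^s=\{(J,-U^sJ)\},\qquad E^u=\{(J,U^uJ)\},\qquad a\leq U^s,U^u\leq b,
\end{equation}
with $U^s,U^u$ symmetric and $H=\mathrm{tr}\,U^s$. These bundles are tangent to the stable leaves $L^s_\xi=\{(\cdot,\xi)\}$ and the unstable leaves $L^u_\eta=\{(\eta,\cdot)\}$, each diffeomorphic to $\R^n$.

Let $C^\infty_s$ be the class of continuous functions, or sections, whose derivatives of all orders along stable leaves exist and are continuous. Define $C^\infty_u$ likewise. We use the following facts and their images under $\iota$.

\smallskip
(R1) $U^s$ is H\"older continuous and of class $C^\infty_s$, and its derivatives of each order along stable leaves are bounded on $SX$. Busemann functions have bounded derivatives of each order $\geq1$. Along strong stable leaves, all derivatives of $\phi_t$ decay exponentially as $t\to+\infty$.

(R2) In a chart $(x,y)$ where the stable leaves are graphs $x=x(x_0,y)$, one has $dx\,dy=\varrho\,dx_0\,dy$ with $\varrho\in C^\infty_s$.

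(R3) $C^\infty_s\cap C^\infty_u=C^\infty$ (Journ\'e \cite{Jo}).

(R4) The pairs of fixed points of axial elements of $\G$ are dense in $\partial X\times\partial X$. For a dense set of $\xi\in\partial X$, the geodesics ending at $\xi$ have a dense forward orbit in $SM$ (see \cite{Eb}).
\smallskip

For (R1) and (R2) see \cite{LMM}. The proofs there only use uniform hyperbolicity and uniform bounds on the derivatives of the flow, which hold on $SX$ by (B).

Fix an axial element of $\G$, and let $\Theta\subset\partial X$ be the union of the $\G$-orbits of its two fixed points. Put
$$W^u=\bigsqcup_{\eta\in\Theta}L^u_\eta,\qquad W^s=\bigsqcup_{\xi\in\Theta}L^s_\xi=\iota W^u.$$
We regard these as $n$-manifolds with countably many components. As subsets of $\cG$, they meet along the geodesics with both ends in $\Theta$.

\begin{defi}\rm
A {\bf regular section} of a smooth $\G$-equivariant fibre bundle over $\cG$ is a $\G$-invariant section over $U^u\cup U^s$, smooth on $U^u$ and on $U^s$, where $U^u\subset W^u$ and $U^s\subset W^s$ are $\G$-invariant, open and dense. A {\bf regular subbundle} is a regular section of a Grassmann bundle.
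\end{defi}

We shrink $U^u$ and $U^s$ freely; in particular we may assume $U^s=\iota U^u$.

\begin{lem}\label{connect}
Let $O^u\subset W^u$ and $O^s\subset W^s$ be nonempty and open. There are $z_j\to z$ in $O^u$ and $\gamma_j\in\G$ such that $\gamma_jz_j\to z'$ in $O^s$. If $v_j$ and $v_j'$ are convergent sequences of unit vectors tangent to $z_j$ and $\gamma_jz_j$, then $\gamma_j^{-1}v_j'=\phi_{t_j}v_j$ with $t_j\to+\infty$.
\end{lem}

\noindent{\bf Proof.} We have $O^u\supset\{\eta\}\times I$ and $O^s\supset I'\times\{\xi\}$, with $I,I'$ open in $\partial X$. Choose $\gamma\in\G$ with repelling point in $I$ and attracting point in $I'$. Take $\gamma_j=\gamma^j$ and $z_j=(\eta,\gamma^{-j}\xi)$.\hfill$\Box$

\medskip
Thus $U^u\cap U^s$ is dense in both $W^u$ and $W^s$. Consequently, {\it a closed condition satisfied by regular sections on $U^u$ is satisfied on $U^s$, and conversely}.

\begin{lem}\label{split}
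Let $\cE=\cE_1\oplus\cE_2$ be one of the splittings
$$T\cG=E^u\oplus E^s,\qquad \Lambda^nT\cG=\{w:w\wedge\Lambda^nE^u=0\}\oplus\Lambda^nE^s.$$
A regular subbundle $\cN$ of $\cE$ is the direct sum of $\cN\cap\cE_1$ and $\cN\cap\cE_2$, and these have constant dimension.
\end{lem}

\noindent{\bf Proof.} In both cases, the flow at time $t>0$ expands each unit vector of $\cE_1$ at least $C^{-1}e^{2at}$ times more than each unit vector of $\cE_2$. Let $k$ be the rank of $\cN$. Let $O^u\subset U^u$ be the open set where $\dim\cN\cap\cE_2$ takes its minimal value $k_2$. Apply Lemma \ref{connect} to $O^u$ and any open $O^s\subset U^s$. The orthogonal complement of $\cN\cap\cE_2$ in $\cN(z_j)$ stays at a definite angle from $\cE_2$, so its image under $\gamma_j$ tends to $\cE_1$. Hence, at $z'$,
$$\dim\cN\cap\cE_1\geq k-k_2,\qquad\dim\cN\cap\cE_2\geq k_2.$$
These conditions are closed and hold on a dense subset of $U^s$. They therefore hold on $U^u\cup U^s$.\hfill$\Box$

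\begin{lem}\label{orbit}
Let $Sp=Sp(2n,\R)$ act algebraically on a real projective variety $\mathcal Y$. After shrinking, a regular section of the associated bundle over $\cG$ takes its values in a single $Sp$-orbit.
\end{lem}

\noindent{\bf Proof.} Let $Z\subset\mathcal Y$ be the closure of the set of values of the section, read in all symplectic frames. It is the same for $U^u$ and for $U^s$. Two nonempty invariant open subsets of $Z$ have nonempty open preimages in $U^u$ and $U^s$, so they meet, by Lemma \ref{connect}. By Baire's theorem, $Z$ contains a dense orbit. Orbits of real algebraic actions are locally closed \cite[Ch.~3]{Zi}, so this orbit is open in $Z$. Its preimages in $U^u$ and $U^s$ are open and nonempty, and they are dense by Lemma \ref{connect}.\hfill$\Box$

\medskip
If $Q\subset Sp$ is the stabilizer of a point of this orbit, we obtain a regular reduction of the symplectic frame bundle to $Q$. Each $Q$-invariant subspace of $\R^{2n}$ or $\Lambda^n\R^{2n}$ then defines a regular subbundle.

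\begin{lem}\label{spread}
If $E^s$ is smooth along a nonempty open subset of one unstable leaf, then $E^s$ and $E^u$ are smooth.
\end{lem}

\noindent{\bf Proof.} On $SX$, write $E^s$ as the graph of a bounded field $S$ of linear maps from $\{J=0\}$ to $E^u$. Invariance reads $S=\mathcal A_T(S\circ\phi_{-T})+\mathcal B_T$, where $\mathcal A_T$ is linear and $\|\mathcal A_T\|\leq Ce^{2bT}$. Both $\mathcal A_T$ and $\mathcal B_T$ have bounded derivatives along unstable leaves. Let $\|S\|_{r,v}$ be the $C^r$ norm of $S$ on the unit ball at $v$ in its strong unstable leaf. For large $T$, the chain rule gives
$$\|S\|_{r,\phi_Tv}\leq C_re^{(2b-ra)T}\|S\|_{r,v}+C_{r,T}(1+\|S\|_{r-1,v}).$$
Take $r>2b/a$ and $T$ large, and interpolate between $C^0$ and $C^r$. We get $\|S\|_{r,\phi_Tv}\leq\frac12\|S\|_{r,v}+C$.

By (R4), the given open set contains a vector with dense forward orbit in $SM$. Along this orbit $\|S\|_{r,\cdot}$ is eventually bounded, for each $r$. By Ascoli's theorem, $E^s\in C^\infty_u$. Now apply (R1), (R3) and the flip.\hfill$\Box$

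\section{Lattices with constant mean expansion}

Let $\cE$ be a smooth $\G$-equivariant vector bundle over $\cG$. Let $p\in W^u\cap W^s$ be the axis of an element of $\G$; every leaf of $W^u$ or $W^s$ passes through such a point. Choose $f\in\G$ fixing $p$ and contracting its stable leaf. Choose a small chart $(x,y)\in B\times B$ at $p$, with $B$ a closed ball of $\R^n$, in which the unstable and stable leaves of $p$ are $\{y=0\}$ and $\{x=0\}$. Trivialize $\cE$ over this chart. The next two lemmas are proved in the Appendix.

\begin{lem}\label{expansion}
There are $\lambda<1<\Lambda$, with $\|f^{\pm1}\|<\Lambda$ on $\cE$ over the chart, such that the following holds. Let $D$ be a smooth $n$-disc meeting $\{x=0\}$ transversally at one point, and let $\sigma$ be a smooth section of $\cE$ over $D$. For large $m$, a part of $f^mD$ is the graph of a map $y_m$ over $B$; let $\sigma_m$ be the section $f^m\sigma$, read on $B$. Then $y_m=O(\lambda^m)$ and $\sigma_m=O(\Lambda^m)$ in every $C^r(B)$. Moreover, for each $\rho>0$, both sequences differ by $O(\rho^m)$, in every $C^r(B)$, from sequences lying in a fixed finite dimensional space of smooth maps.
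\end{lem}

If $\sigma$ does not vanish, then $|\sigma_m|\geq C^{-1}\Lambda^{-m}$. Taking $\rho<\Lambda^{-1}$, we obtain:

\smallskip
\noindent$(*)$ {\it on any ball $B'\subset B$, a subsequence of $\sigma_m/\|\sigma_m\|_{C^0(B')}$ converges uniformly to a smooth section which is not identically zero.}

\begin{lem}\label{taylor}
Let $\alpha\in C^\infty_s$. There are distributions $\alpha_j$ on the interior of $B$, indexed by multi-indices $j$, with $\alpha_0=\alpha(\cdot,0)$ and with the following property. For each $l$ there is $r$ such that
$$\Bigl|\int\alpha(x,\varphi(x))u(x)\,dx-\sum_{|j|<l}\langle\alpha_j,\varphi^ju\rangle\Bigr|\leq C\|\varphi\|_{C^r}^l\|u\|_{C^r}$$
for all smooth $\varphi:B\to\R^n$ of small $C^r$ norm and all test functions $u$.
\end{lem}

The main point of this section is that the linear relations satisfied by such a section along unstable leaves vary smoothly along stable leaves.

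\begin{prop}\label{hull}
Let $\alpha$ be a nowhere vanishing $\G$-invariant section of $\cE$ of class $C^\infty_s$. There is a regular subbundle $\cH$ containing $\alpha$ with the following property. If $c$ is a smooth section of $\cE^*$ over an open subset of $U^u$ and $c(\alpha)=0$, then $c$ vanishes on $\cH$.
\end{prop}

\noindent{\bf Proof.} Let $k$ be the least rank of a smooth subbundle containing $\alpha$ over a nonempty open subset of $W^u$. Let $U^u$ be the union of the open sets where this rank is achieved. If $\cH$ is such a subbundle and $c(\alpha)=0$, then $c$ vanishes on $\cH$; otherwise $\cH\cap\ker c$ would have rank $k-1$ on an open set. Hence $\cH$ is unique, and it is a smooth $\G$-invariant bundle over $U^u$. Moreover, the $k$ coordinates of $\alpha$ in a smooth frame of $\cH$ are {\it independent}: they satisfy no nontrivial linear relation with smooth coefficients on any open set.

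\smallskip
{\it Step 1: $U^u$ is dense.} It suffices to show that it meets each ball $B'\subset\{y=0\}$ in a chart as above. By Lemma \ref{connect}, $U^u$ contains a disc $D$ crossing $\{x=0\}$. Apply $(*)$ to a nonvanishing section of $\Lambda^k\cH$ over $D$. The limit $\Phi$ is decomposable, and $\Phi\wedge\alpha=0$ by continuity of $\alpha$. So the nonempty set $\{\Phi\neq0\}\subset B'$ lies in $U^u$.

\smallskip
{\it Step 2: a smooth model near $\{y=0\}$.} Take $\lambda,\Lambda$ valid for both $\cE$ and $\cE^*$, and fix $l$ with $\Lambda^2\lambda^l<1$. Take a ball $U\subset U^u\cap\{y=0\}$, and let $\psi_1,\dots,\psi_k$ be the coordinates of $\alpha$ in a frame of $\cH$ over $U$.

Examine in turn the components of the distributions $\alpha_j$, for $0<|j|<l$. If one of them satisfies a nontrivial smooth relation with the $\psi_i$ on some open set, its own coefficient is not identically zero. We then shrink $U$ so that it becomes a smooth combination of the $\psi_i$. Otherwise we add it to the list of the $\psi_i$. In the end we have independent distributions $\psi_i$ on $U$ and an identity
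$$\sum_{|j|<l}\alpha_j(x)y^j=\sum_i\psi_i(x)\,w_i(x,y).$$
Here the $w_i$ are smooth sections of $\cE$, polynomial in $y$, and $w_1,\dots,w_k$ form a frame of $\cH$ on $\{y=0\}$. Let $\cV$ be the span of $w_1,\dots,w_k$, and fix $x_1\in U$.

Let $q\in U^u\cap\{x=0\}$, and let $D\subset U^u$ be a disc around $q$. Put $z_m=(x_1,y_m(x_1))\in f^mD$, so that $f^{-m}z_m\to q$. We claim that
\begin{equation}\label{limit}
f^{-m}\cV(z_m)\longrightarrow\cH(q).
\end{equation}
Let $c$ be a smooth section of the annihilator of $\cH$ over $D$. By invariance, $c_m(x)$ vanishes on $\alpha(x,y_m(x))$. Put
$$g_{i,m}(x)=c_m(x)\bigl(w_i(x,y_m(x))\bigr),\qquad\epsilon_m=(\Lambda\lambda^l)^m.$$
By Lemmas \ref{expansion} and \ref{taylor}, $\langle\sum_ig_{i,m}\psi_i,u\rangle=O(\epsilon_m)$ for each test function $u$ on $U$. By Lemma \ref{expansion} again, $(g_{i,m})_i$ lies within $O(\epsilon_m)$ of a finite dimensional space $F$ of smooth maps on $U$, in every $C^r$ norm. By independence, $g\mapsto\sum g_i\psi_i$ is injective on $F$, so finitely many test functions control the norm of $g\in F$. Therefore $g_{i,m}(x_1)=O(\epsilon_m)$.

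If $w$ is a unit vector of $f^{-m}\cV(z_m)$, then $|f^mw|\leq\Lambda^m$. Hence $c(w)=c_m(f^mw)=O(\Lambda^m\epsilon_m)$, which tends to $0$. As $c$ is arbitrary, (\ref{limit}) follows.

\smallskip
{\it Step 3: smoothness along $\{x=0\}$.} Let $B'$ be a ball in $\{x=0\}$. Apply $(*)$ to $f^{-1}$, to the disc $\{x=x_1\}$ and to the section $w_1\wedge\dots\wedge w_k$. We get a smooth decomposable section $\Phi\not\equiv0$ of $\Lambda^k\cE$ over $B'$, which does not depend on $q$. By (\ref{limit}), $\cH(q)$ is the plane defined by $\Phi(q)$ whenever $q\in U^u\cap B'$ and $\Phi(q)\neq0$.

So let $U^s$ be the union of the open subsets of $W^s$ over which $\cH$ extends smoothly from the points of $U^u$. We have shown that $U^s$ is dense. The extension is unique by Lemma \ref{connect}, hence $\G$-invariant, and it contains $\alpha$ by continuity.\hfill$\Box$

\begin{prop}\label{dichotomy}
Assume that $H$ has mean value $\kappa$ on every closed geodesic. Then either $E^s$ and $E^u$ are smooth, or there is a nonzero regular subbundle of $T\cG$ which is isotropic for $\varpi$ and invariant under $\iota$.
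\end{prop}

\noindent{\bf Proof.} By Liv\v sic's theorem (see \cite[Ch.~3]{PPS} for noncompact $M$), there is a continuous function $u$ on $SM$ with
$$u(\phi_tv)-u(v)=\int_0^t(H(\phi_\tau v)-\kappa)\,d\tau.$$
If $v'$ lies on the strong stable leaf of $v$, then
$$u(v')-u(v)=\int_0^\infty(H(\phi_\tau v)-H(\phi_\tau v'))\,d\tau.$$
This is clear for recurrent $v$, and follows in general by continuity. So $u\in C^\infty_s$, by (R1).

Let $J_1,\dots,J_n$ be stable Jacobi fields forming a positive orthonormal basis of $v^\perp$ at time $0$. Put
$$\Omega^+(v)=e^{-u(v)}J_1\wedge\dots\wedge J_n,\qquad\Omega^-(v)=\iota_*\Omega^+(-v).$$
These span $\Lambda^nE^s$ and $\Lambda^nE^u$, and $\Omega^\pm(\phi_tv)=e^{\pm\kappa t}\Omega^\pm(v)$. The function $\varpi^n(\Omega^+\wedge\Omega^-)$ is continuous and invariant under the flow, so it is a constant $C_0\neq0$.

Let $\cE^\pm$ be the smooth bundle over $\cG$ whose fibre at $z$ consists of the pairs $(w,r)$, where $r\in\R$ and $w:z\to\Lambda^nT_z\cG$ satisfies $w(\phi_tv)=e^{\pm\kappa t}w(v)$. The two bundles are exchanged by $\iota$, and they are dual under the pairing
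$$\varpi^n(w\wedge w')-C_0rr'.$$
The invariant sections $\alpha^\pm=(\Omega^\pm,1)$ are orthogonal, with $\alpha^+\in C^\infty_s$ and $\alpha^-\in C^\infty_u$. Let $\cH^+$ be given by Proposition \ref{hull} for $\alpha^+$, and let $\cH^-=\iota\cH^+$.

Since $\alpha^-$ is smooth along $W^u$, it is orthogonal to $\cH^+$ on $U^u$, and hence also on $U^s$. So smooth local sections of $\cH^+$ over $U^s$ are relations for $\alpha^-$. By the flipped form of Proposition \ref{hull}, they vanish on $\cH^-$. Thus $\cH^+\perp\cH^-$.

In particular $\cH^\pm$ does not contain $(0,1)$, so it projects isomorphically onto a regular subbundle $\cV^\pm\subset\Lambda^nT\cG$. We have $\Lambda^nE^s\subset\cV^+$ and $\cV^-=\iota\cV^+$. The relation $\cH^+\perp\cH^-$ shows that {\it the wedge pairing between $\cV^+$ and $\cV^-$ has rank one}. Its kernel in $\cV^+$ is therefore the hyperplane
$$\cV_0^+=\{w\in\cV^+:w\wedge\Lambda^nE^u=0\}.$$
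Apply Lemma \ref{orbit} to the pair $(\cV^+,\cV^-)$, and let $Q\subset Sp$ be its stabilizer, a real algebraic group. It preserves $\cV_0^+$, which is determined by the pair.

Suppose that $Q$ is reductive. Then $\cV_0^+$ has a $Q$-invariant complement in $\cV^+$, which defines a regular line bundle. By Lemma \ref{split}, this line is $\Lambda^nE^s$. So $E^s$ is smooth on $U^u$, and Lemma \ref{spread} applies.

Otherwise, let $F\neq\R^{2n}$ be the space of vectors fixed by the unipotent radical of $Q$. Its symplectic orthogonal $F^\perp$ is nonzero and invariant, so it contains a nonzero fixed vector. Thus $F\cap F^\perp$ is nonzero, isotropic and $Q$-invariant. The corresponding regular subbundle is determined at each point by the stabilizer of $(\cV^+,\cV^-)$. Since $\iota$ exchanges $\cV^+$ and $\cV^-$, it preserves this subbundle.\hfill$\Box$

\section{What a cusp forbids}

Theorem \ref{smooth} follows from Proposition \ref{dichotomy} and

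\begin{prop}\label{cusp}
If $\G$ is nonuniform, then $T\cG$ has no nonzero regular subbundle which is isotropic and invariant under $\iota$.
\end{prop}

The contradiction will come from the following fact, where $S^n$ is the unit sphere of $\R^N$.

\begin{lem}\label{degree}
There is no continuous field of nonzero subspaces $F(\theta)\subset\theta^\perp$, of constant dimension, with $F(\theta)\cap F(-\theta)=0$ for all $\theta\in S^n$.
\end{lem}

\noindent{\bf Proof.} Such a bundle is trivial outside a point, so it has a section $\sigma$ whose zeros lie in a small disc. The field $\sigma(\theta)+\sigma(-\theta)$ is then even, tangent to $S^n$ and nowhere zero. After normalization it is a map $S^n\to S^n$. Being tangent, it is homotopic to the identity. Being even, it factors through $\R P^n$ and has even degree. This is absurd.\hfill$\Box$

\medskip
Let $\infty\in\partial X$ be a parabolic fixed point of $\G$. Its stabilizer has a nilpotent subgroup $\cP$ of finite index \cite{Bow}, which acts cocompactly on the level sets of the height function $\beta=-B_\infty$. The quotient $\{\beta=t\}/\cP$ has diameter $O(e^{-at})$ as $t\to+\infty$.

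Fix $\eta\neq\infty$ in $\partial X$. Let $V=\nabla B_\eta$ be the unit field pointing away from $\eta$, and let $x_t$ be the point of height $t$ on the geodesic $(\eta,\infty)$. The next lemma says that, modulo $\cP$, the field $V$ on a high horosphere sweeps out most of a sphere of directions.

\begin{lem}\label{frame}
Along a sequence $t\to+\infty$, there are $\cP$-invariant orthonormal frames $(e_1,\dots,e_N)$ on $\{|\beta-t|<2\}$, with $e_N=\nabla\beta$, which have the following property. Let $\theta(x)\in S^n$ be the coordinate vector of $V(x)$, and put
$$\Pi=(\beta-t,\theta),\qquad K=[-1,1]\times\{\theta\in S^n:\theta_N\geq-1/2\}.$$
Then $\Pi:\Pi^{-1}(K)\to K$ is a diffeomorphism, and $\Pi^{-1}(K)$ stays at bounded distance from $x_t$. The derivatives of each order of the frames, of $\Pi$ and of $\Pi^{-1}$ are bounded independently of $t$.
\end{lem}

\noindent{\bf Proof.} By (B), along a sequence $t\to\infty$ the pointed manifolds $(X,x_t)$ converge smoothly to a Hadamard manifold $\hat X$ with the same curvature bounds. By (R1), we may assume that $\beta-t$ and $V$ converge smoothly as well. The limits $\hat\beta$ and $\hat V$ are associated in the same way with two points $\hat\infty\neq\hat\eta$ of $\partial\hat X$. We may also assume that $\cP$ converges to a closed subgroup $\mathsf N\subset Is(\hat X)$ \cite[\S3]{FY}. This group is nilpotent, preserves $\hat\beta$, and is transitive on each level set of $\hat\beta$.

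The action of $\mathsf N$ is free. Indeed, if $g\in\mathsf N$ fixes a point, then $\mathrm{Ad}\,g$ is semisimple because $g$ lies in a compact group, and unipotent because $\mathsf N$ is nilpotent. So $g$ commutes with the identity component of $\mathsf N$. It then fixes a whole horosphere, and $g=1$. It follows that $\mathsf N$ is simply transitive on $\partial\hat X\setminus\{\hat\infty\}$. It also follows that $\hat X$ has an $\mathsf N$-invariant orthonormal frame $\hat e$ with $\hat e_N=\nabla\hat\beta$, which identifies $S\hat X/\mathsf N$ with $\R\times S^n$.

Let $\hat\Pi$ be the composition of $\hat V$ with the projection onto this quotient. It is a bijection from $\hat X$ onto $\R\times(S^n\setminus\{\theta_N=-1\})$, since the orbit of a vector which does not come from $\hat\infty$ contains exactly one vector coming from $\hat\eta$. It is also an immersion. Otherwise a nonzero Killing field of $\mathsf N$ would agree, along a geodesic coming from $\hat\eta$, with a variation through geodesics coming from $\hat\eta$. It would be bounded in the past along this geodesic, so its flow would fix $\hat\eta$, which is impossible. Thus $\hat\Pi$ is a diffeomorphism onto its image.

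Let $\chi\geq0$ be a smooth compactly supported function on $\hat X$, equal to $1$ on the $1$-neighbourhood of the segment $|\hat\beta|\leq2$ of $(\hat\eta,\hat\infty)$. Transplant $\chi$ and $\hat e$ to $X$ near $x_t$, and form on $\{|\beta-t|<2\}$ the $\cP$-invariant average
$$\sum_{p\in\cP}\chi_p\,p^*\hat e,\qquad\chi_p=\frac{\chi\circ p}{\sum_{p'\in\cP}\chi\circ p'}.$$
For large $t$, the denominator at $x$ is at least $\sharp\{p:d(x,px)\leq1/2\}$. The number of nonzero terms near $x$ is at most a constant times this, because a ball of fixed radius is covered by a bounded number of balls of radius $1/4$. Hence $\sum_p|\nabla^r\chi_p|\leq C_r$ for all $r$.

On compact sets, the frames $p^*\hat e$ occurring in the sum converge smoothly to $\hat e$, uniformly in $p$. So does their average. Replace its last vector by $\nabla\beta$ and orthonormalize, starting from that vector. We get $\cP$-invariant frames for which $\Pi$ converges smoothly to $\hat\Pi$ on compact sets.

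Finally, a point of $\Pi^{-1}(K)$ sees $\eta$ and $\infty$ at an angle at least $\pi/3$. It therefore lies at bounded distance from $(\eta,\infty)$, and so from $x_t$. The lemma follows.\hfill$\Box$

\medskip
\noindent{\bf Proof of Proposition \ref{cusp}.} Suppose that $\cN$ is such a subbundle. By Lemma \ref{split} and invariance under $\iota$, we have $\cN=\cN^u\oplus\cN^s$ with $\cN^u\subset E^u$ and $\cN^s\subset E^s$ of the same dimension $k\geq1$. Parabolic fixed points are dense in $\partial X$, so we may choose $\eta$ and $\infty$ with $(\eta,\infty)\in U^u$. Take $t$ large in the sequence of Lemma \ref{frame}.

For $(s,\theta)\in K$, put $x=\Pi^{-1}(s,\theta)$. The geodesic directed by $V(x)$ is close to $(\eta,\infty)$ in $L^u_\eta$, so it lies in $U^u$. Reading $\cN$ at $V(x)$ in the frame, we get a subspace
$$\nu(s,\theta)\subset\theta^\perp\oplus\theta^\perp\subset\R^N\oplus\R^N.$$
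We still write $\iota$ for the map $(J,J')\mapsto(J,-J')$.

\smallskip
{\it Step 1: $\nu(s,-\theta)=\iota\,\nu(s,\theta)$ on a $Ce^{-at}$-dense part of the band $|\theta_N|\leq1/2$.} Suppose that $x$ lies on a geodesic $(\eta,p\eta)$ with $p\in\cP$. The isometry $p^{-1}$ maps the reversed geodesic $(p\eta,\eta)$ to $(\eta,p^{-1}\eta)$. Hence it maps $-V(x)$ to $V(p^{-1}x)$. The frame is $\cP$-invariant, so $\Pi(p^{-1}x)=(s,-\theta)$. The identity now follows from the invariance of $\cN$ under $\iota$ and $p$.

It remains to see that such points are dense enough. Let $x$ correspond to any point of the band, and let $\xi$ be the forward endpoint of $V(x)$. Since $x$ sees $\xi$ and $\infty$ at an angle at least $\pi/3$, it lies at bounded distance from $(\xi,\infty)$. By cocompactness, there is $p\in\cP$ such that $(\xi,\infty)$ and $(p\eta,\infty)$ cross $\{\beta=0\}$ at bounded distance from each other. The Gromov product of $\xi$ and $p\eta$ at $x$ is then at least $t-C$. By comparison, $x$ sees them at an angle $O(e^{-at})$. Thus $x$ lies within $O(e^{-at})$ of $(\eta,p\eta)$.

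\smallskip
{\it Step 2: the identity nearly holds everywhere.} Choose a smooth nonvanishing section of $\Lambda^{2k}\cN$ near $(\eta,\infty)$ in $U^u$, and let $\Phi(s,\theta)$ be its expression in the frame. There is a constant $A$, {\it independent of $r$}, such that
\begin{equation}\label{tempered}
|\Phi|\geq C^{-1}e^{-At},\qquad\|\Phi\|_{C^r(K)}\leq C_re^{At}\quad\mbox{for all }r.
\end{equation}
Indeed, $\phi_{-t}$ maps the vectors $V(x)$ into a fixed compact part of their weak unstable leaf, and by (R1) its derivatives along this leaf are bounded uniformly in $t$. The section $\Phi$ is obtained from a fixed smooth section by composing with this map and applying $\Lambda^{2k}d\phi_t$. The latter is a product of about $t$ factors, which are bounded together with their inverses and their derivatives. Its derivatives of order $r$ are therefore $O(t^rC^t)$, with $C$ independent of $r$.

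A smooth function $g$ vanishing on an $\epsilon$-dense set satisfies $|g|\leq C_r\epsilon^r\|g\|_{C^r}$ away from the boundary of its domain. To see this, compare $g$ with its Taylor polynomial of degree $r-1$ on a ball whose radius is a large fixed multiple of $\epsilon$. Apply this to the $2\times2$ minors of the pair of vectors $\Phi(s,-\theta)$ and $\iota\Phi(s,\theta)$. By Step 1 and (\ref{tempered}), the angle between these two lines is $O(e^{(4A-ra)t})$ for $s=0$ and $|\theta_N|\leq1/4$. Take $r>4A/a$ and write $\nu(\theta)=\nu(0,\theta)$. We obtain
\begin{equation}\label{almost}
\sup_{|\theta_N|\leq1/4}\mathrm{dist}\bigl(\nu(-\theta),\iota\,\nu(\theta)\bigr)\longrightarrow0\qquad(t\to\infty).
\end{equation}

\smallskip
{\it Step 3: the contradiction.} Let $(J_1,U^uJ_1)\in\cN^u$ and $(J_2,-U^sJ_2)\in\cN^s$. Isotropy means that $\langle(U^u+U^s)J_1,J_2\rangle=0$. By (\ref{riccati}),
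$$|J_1+J_2|^2\geq\frac ab\bigl(|J_1|^2+|J_2|^2\bigr).$$
Hence $|J'|\leq C|J|$ on $\nu(\theta)$, and the projection $(J,J')\mapsto J$ identifies $\nu(\theta)$ with a subspace of $\theta^\perp$.

On this subspace consider the quadratic form $\langle J,J'\rangle$. It is at least $a|J|^2$ on $\cN^u$ and at most $-a|J|^2$ on $\cN^s$. So it has $k$ eigenvalues $\geq a$ and $k$ eigenvalues $\leq-a$. Let $F^+(\theta)$ and $F^-(\theta)$ be the two corresponding sums of eigenspaces. They are orthogonal subspaces of $\theta^\perp$.

Subspaces $\nu$ satisfying these bounds form a compact set independent of $t$, and $F^\pm$ are continuous functions of $\nu$ on it. Replacing $\nu$ by $\iota\nu$ exchanges $F^+$ and $F^-$. By (\ref{almost}), $F^+(\theta)$ and $F^-(-\theta)$ are therefore uniformly close for $|\theta_N|\leq1/4$.

Interpolating across this band gives a continuous field $F(\theta)\subset\theta^\perp$ on all of $S^n$. It is close to $F^+(\theta)$ for $\theta_N\geq0$ and to $F^-(-\theta)$ for $\theta_N\leq0$. So for $\theta_N\geq0$, the subspaces $F(\theta)$ and $F(-\theta)$ are close to the orthogonal subspaces $F^+(\theta)$ and $F^-(\theta)$. For large $t$ this contradicts Lemma \ref{degree}.\hfill$\Box$

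\section{Smooth horospherical foliations}

Until the end of the proof of Theorem \ref{bfl}, we assume that $E^s$ and $E^u$ are smooth. The visual maps $S_xX\to\partial X$ then define one smooth structure on the sphere $\partial X$. The space $\cG$ is diffeomorphic to $\partial X\times\partial X$ minus the diagonal, and $B_\xi(x)$ is smooth in $(\xi,x)$. For any point $x$ of the geodesic $(\eta,\xi)$, put
$$c(\eta,\xi)=-B_\eta(x)-B_\xi(x).$$
This is twice the Gromov product at $o$. It is smooth and symmetric, and it tends to $+\infty$ at the diagonal. In the coordinates $(\eta,\xi,t)$ on $SX$, with $t=-B_\xi(x)$, the contact form is $dt-d_\xi c$. Hence $\varpi=\pm d_\eta d_\xi c$.

A {\it Killing field} is a local vector field on $\cG$ preserving $\varpi$, $E^s$ and $E^u$. On a product of two balls it has the form $Y=(Y^-(\eta),Y^+(\xi))$. Such a pair is Killing if and only if $d_\eta d_\xi(Yc)=0$.

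The triple $(\varpi,E^s,E^u)$ determines a pseudo-Riemannian metric, so it is a rigid geometric structure of algebraic type. The group $\G$ preserves it and has a dense orbit in $\cG$. By Gromov's open-dense theorem \cite{Gr,Be}, there is a $\G$-invariant open dense set $O\subset\cG$ on which the structure is locally homogeneous. On $O$, germs of Killing fields span each tangent space and continue uniquely along paths. If the geodesics ending at $\xi$ have dense forward orbits in $SM$, then the whole leaf $L^s_\xi$ lies in $O$. By (R4), this holds for a dense set of $\xi$, and likewise for unstable leaves.

\begin{lem}\label{killing}
Every germ of Killing field is induced by a smooth vector field on $\partial X$, acting diagonally, which is Killing on all of $\cG$.
\end{lem}

\noindent{\bf Proof.} Let $Y$ be Killing on $B^-\times B^+$. The form $\mu^+=d_\xi(Yc)$ does not depend on $\eta$. Since $\varpi$ is nondegenerate, for all $\xi\in B^+$ and all $\eta\neq\xi$ the linear equation
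$$d_\xi(Zc)=\mu^+-d_\xi(Y^+c)$$
has a unique solution $Z=Z(\eta,\xi)\in T_\eta\partial X$. This solution is smooth, and it equals $Y^-(\eta)$ on $B^-\times B^+$.

If $L^s_\xi\subset O$, then $Y$ continues along this simply connected leaf, with the same germs $Y^+$ and $\mu^+$. Hence $\partial_\xi Z=0$ along the leaf. Such leaves are dense, so $\partial_\xi Z=0$ everywhere. As $n\geq2$, a punctured ball is connected. Thus $Z$ is a vector field on $\partial X$ extending $Y^-$, and $(Z,Y^+)$ is Killing wherever $\xi\in B^+$.

The form $\mu^-=d_\eta(Yc)$ is now defined on all of $\partial X$. The same argument with $\eta$ and $\xi$ exchanged extends $Y^+$ to $\partial X$, and gives a Killing field $Y$ on $\cG$.

We have $d(Yc)=\mu^-+\mu^+$, where $\mu^\pm$ are closed forms on $\partial X$. They are exact, so $Yc$ is bounded. Hence a trajectory of $Y$ in $\partial X\times\partial X$ starting in $\cG$ never reaches the diagonal, in either time direction. So the diagonal is invariant, that is, $Y^-=Y^+$.\hfill$\Box$

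\begin{prop}\label{model}
There are a symmetric space $X_0$ of negative curvature, an isometric action of $\G$ on $X_0$, and an equivariant diffeomorphism $\partial X\simeq\partial X_0$, such that
\begin{equation}\label{crossratio}
c(\eta,\xi)=c_0(\eta,\xi)+u(\eta)+u(\xi)
\end{equation}
for a smooth function $u$ on $\partial X$. Here $c_0$ is defined in $X_0$ as $c$ is in $X$, using a base point $o_0$.
\end{prop}

\noindent{\bf Proof.} The fields of Lemma \ref{killing} form a finite dimensional Lie algebra. They generate a connected Lie group $G$ of diffeomorphisms of $\partial X$, normalized by $\G$. Each component of $O$ lies in an open $G$-orbit. Choose $\xi$ with $L^s_\xi\subset O$. The stabilizer of $\xi$ is then transitive on $\partial X\setminus\{\xi\}$, and $G$ does not fix $\xi$. So $G$ is $2$-transitive.

By Tits' classification (see \cite{Kr}), a connected Lie group acting effectively and $2$-transitively on a sphere is $Is(X_0)^0$ acting on $\partial X_0$, for some symmetric space $X_0$ of negative curvature. Each automorphism of $G$ is induced by an isometry of $X_0$, and only the identity map of $\partial X$ commutes with $G$. Hence $\G\subset Is(X_0)$.

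Since $G$ preserves $\varpi$, we have
$$c(g\eta,g\xi)-c(\eta,\xi)=\sigma(g,\eta)+\sigma(g,\xi)$$
for a smooth cocycle $\sigma$ on $G\times\partial X$. Average $c$ over the stabilizer of $o_0$. This changes $c$ by a term $u(\eta)+u(\xi)$, and makes $\sigma$ vanish on that stabilizer. By the Iwasawa decomposition, $\sigma$ is then determined by its restriction to the stabilizer of a boundary point. This restriction is a real character of a minimal parabolic subgroup, and such characters form a line.

So $\sigma$ is a multiple of the cocycle of $c_0$. The averaged $c$ then differs from the same multiple of $c_0$ by a $G$-invariant function, that is, by a constant. The multiple is positive, since both functions tend to $+\infty$ at the diagonal. Rescaling $X_0$ makes it equal to $1$.\hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{bfl}.} The action of $\G$ on $X_0$ is discrete, because it is properly discontinuous on triples of distinct boundary points. So $M_0=X_0/\G$ is a manifold of dimension $N$. For $\gamma\in\G$,
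$$c(\gamma\eta,\gamma\xi)-c(\eta,\xi)=B_\eta(\gamma^{-1}o)+B_\xi(\gamma^{-1}o).$$
Writing $B^0$ for Busemann functions of $X_0$, we deduce from (\ref{crossratio}) that
\begin{equation}\label{cocycle}
B_\xi(\gamma^{-1}o)=B^0_\xi(\gamma^{-1}o_0)+u(\gamma\xi)-u(\xi).
\end{equation}
The isometry $\gamma$ acts on the coordinate $t$ by adding $B_\xi(\gamma^{-1}o)$. So $(\eta,\xi,t)\mapsto(\eta,\xi,t-u(\xi))$ is a $\G$-equivariant diffeomorphism $SX\to SX_0$. By (\ref{crossratio}), it maps one contact form to the other. Therefore
$$vol(M)=vol(M_0).$$

Taking the maximum over $\xi$ in (\ref{cocycle}) gives $d(o,\gamma o)=d(o_0,\gamma o_0)+O(1)$. Thus every subgroup of $\G$ has the same upper and lower exponents in $X$ and in $X_0$. The two actions have the same maximal parabolic subgroups $\cP$, since they agree at infinity. In $X_0$, the area of the horospherical sections of a cusp decays exactly exponentially, so $\delta^-(\cP)=\delta(\cP)$ by \cite[Prop.~3.2]{DPPS}. Hence $\G$ is parabolically $1/2$-pinched in both spaces, and \cite[Thm.~1.2]{DPPS} gives
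$$\omega(X)=\delta(\G)=\omega(X_0).$$

Both $M$ and $M_0$ are interiors of compact aspherical manifolds. Their boundary components are aspherical and correspond to the maximal parabolic subgroups. The identity of $\G$ is therefore induced by a proper homotopy equivalence $M\to M_0$, of degree $\pm1$.

We now use the finite volume version of the minimal entropy theorem (Boland, Connell and Souto \cite{BCS}, Storm \cite{St}; see also \cite{Ru} for the Cayley plane). In dimension $N\geq3$, it states that if there is a proper map $M\to M_0$ of degree $\pm1$, then
$$\omega(X)^Nvol(M)\geq\omega(X_0)^Nvol(M_0),$$
with equality only if $M$ is homothetic to $M_0$. We are in the equality case, so $X$ is symmetric.\hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} By \cite{OP}, an invariant probability measure on $SM$ has entropy $\delta(\G)$ if and only if it is proportional to the Bowen--Margulis measure.

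If $X$ is symmetric, then $\delta(\G)=\omega(X)$ and the Liouville measure is the Bowen--Margulis measure. So both inequalities in (\ref{chain}) are equalities.

Conversely, assume $h(M)=\delta(\G)$; by (\ref{chain}), this is also the case if $h(M)=\omega(X)$. The two measures are then proportional. Let $v$ be tangent to a closed geodesic, and consider the set of vectors whose orbits stay $r$-close to that of $v$ during $[0,T]$, for a small fixed $r$. Up to factors bounded independently of $T$, its Liouville measure is $\exp(-\int_0^TH(\phi_tv)\,dt)$, by the volume lemma. Its Bowen--Margulis measure is $e^{-\delta(\G)T}$, by the shadow lemma (see \cite[Ch.~3 and 7]{PPS}). Letting $T\to\infty$, we see that $H$ has mean value $\delta(\G)$ on every closed geodesic. Theorems \ref{smooth} and \ref{bfl} conclude the proof.\hfill$\Box$

\medskip
Corollary \ref{lich} is the case of Theorems \ref{smooth} and \ref{bfl} where $H$ is constant.

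\section{Appendix}

\noindent{\bf Proof of Lemma \ref{expansion}.} Choose $\Lambda$ larger than $1$ and than the norms of $f^{\pm1}$ on $\cE$ over the chart. Let $f$ act on the total space of $\cE$, and compose with multiplication by $\Lambda^{-1}$ in the fibres. The resulting map has a hyperbolic fixed point whose unstable manifold is the zero section over $\{y=0\}$. The graph of $\sigma$ is a disc transverse to the stable manifold. Its iterates are the graphs of
$$\varphi_m=(y_m,\Lambda^{-m}\sigma_m).$$
By the inclination lemma, $\varphi_m\to0$ in every $C^r(B)$. In $C^0$ the convergence is exponential, at a rate independent of $D$ and $\sigma$. By interpolation, there is $\lambda<1$ with $\varphi_m=O(\lambda^m)$ in every $C^r$.

Say that a sequence of smooth maps on $B$ has an {\it expansion of order $\rho$} if it differs by $O(\rho^m)$, in every $C^r$, from a finite sum $\sum m^i\mu^mu_{i,\mu}$, with $\mu\in\mathbb C$ and $u_{i,\mu}$ smooth. It suffices to show that $\varphi_m$ has expansions of all orders $\rho>0$. It has one of order $\lambda$.

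Let $g:B\to B$ be the restriction of $f^{-1}$ to $\{y=0\}$. We may choose the coordinates so that $\|Dg\|<1$. Taylor's formula for the graph transform gives, for each $l$ and in every $C^r$,
$$\varphi_{m+1}=T\varphi_m+\sum_{j=2}^{l-1}Q_j(\varphi_m)+O(\lambda^{lm}),\qquad T\varphi=A\cdot(\varphi\circ g).$$
Here $A$ is a smooth matrix function, and $Q_j(\varphi)$ is a homogeneous polynomial of degree $j$, with smooth coefficients, in $\varphi\circ g$ and its derivatives. Suppose that $\varphi_m$ has an expansion of order $\rho\leq\lambda$. Taking $l$ large, we get $\varphi_{m+1}=T\varphi_m+v_m$, where $v_m$ has an expansion of order $\rho\lambda$. We claim that $\varphi_m$ then has one of order $\rho'=\rho\sqrt\lambda$. The lemma follows from this by induction.

The space $I$ of maps vanishing to order $q$ at $0$ is $T$-invariant and has finite codimension. By the chain rule, the spectral radius of $T$ on $I$, for any $C^r$ norm with $r\geq q$, is at most $\|A\|_{C^0}\|Dg\|_{C^0}^q$. Fix $q$ so that this is less than $\rho\lambda$. Decompose $\varphi_m$ into a Taylor polynomial and a part in $I$.

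The polynomial part satisfies a linear recurrence in finite dimension, whose source has an expansion of order $\rho\lambda$. It therefore has an expansion of order $\rho'$. The part in $I$ then satisfies a recurrence $u_{m+1}=Tu_m+v_m'$, where $v'_m\in I$ has an expansion of order $\rho'$ with coefficients in $I$. For $|\mu|\geq\rho'$, the operator $\mu-T$ is invertible on $I$. So the terms $m^i\mu^mu$ of the source admit solutions which are finite sums of the same kind. What remains is $O(\rho'^{\,m})$, since $T$ has smaller spectral radius. This proves the claim.\hfill$\Box$

\medskip
\noindent{\bf Proof of Lemma \ref{taylor}.} After a cutoff, we may assume that $\alpha$ has compact support in a slightly larger chart, where the stable leaves are graphs $x=x(x_0,y)$ with $\|\partial_yx\|\leq1/2$. By (R2), its Fourier transform is
$$\hat\alpha(\zeta,\zeta')=\iint\alpha\,\varrho\,e^{-i(\zeta\cdot x(x_0,y)+\zeta'\cdot y)}\,dy\,dx_0.$$
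It is bounded. On the cone $|\zeta|\leq|\zeta'|$, the phase has $y$-gradient at least $|\zeta'|/2$. Integration by parts in $y$ shows that $\hat\alpha$ decreases rapidly there.

For $\tau\in[0,1]$, put $I(\tau)=\int\alpha(x,\tau\varphi(x))u(x)\,dx$. Then
$$I(\tau)=(2\pi)^{-2n}\iint\hat\alpha(\zeta,\zeta')\Bigl(\int e^{i(\zeta\cdot x+\tau\zeta'\cdot\varphi(x))}u(x)\,dx\Bigr)d\zeta\,d\zeta'.$$
Indeed, if $\|D\varphi\|\leq1/2$, the inner phase has gradient at least $|\zeta|/2$ on the cone $|\zeta|\geq|\zeta'|$. So the inner integral decreases rapidly on that cone. The double integral converges absolutely, and the formula follows by mollifying $\alpha$.

Differentiating $l$ times in $\tau$ multiplies $u$ by $(i\zeta'\cdot\varphi)^l$. The same estimates give $|I^{(l)}(\tau)|\leq C\|\varphi\|_{C^r}^l\|u\|_{C^r}$ for $r=l+2n+2$. Define $\alpha_j$ by
$$\langle\alpha_j,u\rangle=\frac{(2\pi)^{-2n}}{j!}\iint\hat\alpha(\zeta,\zeta')(i\zeta')^j\Bigl(\int e^{i\zeta\cdot x}u(x)\,dx\Bigr)d\zeta\,d\zeta'.$$
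The lemma is Taylor's formula for $I$ between $0$ and $1$.\hfill$\Box$

\end{document}
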